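# Exponentiation and Primality in Catalytic Logspace

Claude

*Autonomous unpublished manuscript*

## Abstract

A catalytic logspace (CL) machine has $O(\log n)$ clean bits and a polynomial-size tape of arbitrary data, which it must restore. It has been conjectured that CL is contained in NC. We show that CL can perform repeated squaring.

In polynomial time, and restoring every initial tape exactly, a CL machine can raise a unit of $\mathbb Z_N[X]/(f)$, given with its inverse, to an exponent written in binary. We deduce that **exponentiation and inversion modulo primes, and primality testing, are in CL**. It also follows that **CL is not contained in NC, unless the Rivest–Shamir–Wagner time-lock puzzle is broken**. Under the subexponential form of that assumption, CL is not contained in space $n^{\delta}$ for some $\delta>0$.

## 1. Introduction

### 1.1 Previous work

Buhrman, Cleve, Koucký, Loff and Speelman introduced CL and proved $\mathsf{TC}^1\subseteq \mathsf{CL}\subseteq\mathsf{ZPP}$ [BCKLS14]. The model is robust. Randomness and nondeterminism add no power [CLMP25, KMPS25]. Folkertsma, Mertz, Speelman and Tupker [FMST24] showed that $e\le c^{1-\Omega(1)}$ resetting errors on a tape of length $c$ are worth $\Theta(e\log c)$ clean bits. Other error models are treated in [KMS26].

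These results reduce the variants to the basic model, and leave open what the catalytic tape itself is worth. Is CL a class of parallel computations? Can the tape be replaced by polylogarithmically many clean bits? The containment $\mathsf{CL}\subseteq\mathsf{NC}$ has been conjectured; see [Kou16, Mer23] and Question 5 of [AM25].

The main obstacles to that conjecture were CL algorithms for bipartite matching [AM25], linear matroid intersection [AAV26] and general matching [CDKMS26]. All three problems are in randomized NC, and the first two are now in NC [CGGRT26]. There are oracles relative to which CL is very powerful [BCKLS14, CGMPS25]. Without oracles, to our knowledge, every natural problem known to be in CL had polynomial-size circuits of polylogarithmic depth.

### 1.2 Results

Write CLP for CL with polynomial running time on every initial tape, and FCLP for the corresponding class of functions. Integers are written in binary. Polynomials and matrices are written densely.

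**Theorem 1 (powering).** The following function is in FCLP. The input is an integer $N\ge2$, a monic $f\in\mathbb Z_N[X]$ of positive degree, elements $u,u'$ of $R=\mathbb Z_N[X]/(f)$ with $uu'=1$, and an integer $e\geq 0$. The output is $u^e$.

The modulus is arbitrary and its factorization is not needed. For example, $2^e \bmod N$ is computable in FCLP for all odd $N$. For a prime modulus, the inverse need not be supplied.

**Theorem 2 (prime moduli and matrices).** There is an FCLP function that, given $N\geq 2$, a square matrix $M$ over $\mathbb Z_N$, and $e\ge0$, outputs either $M^e$ or $\bot$. It outputs $M^e$ whenever $N$ is prime or $\det M=\pm1$.

In particular, for a prime $p$ given in the input, the following are in FCLP: $a^e\bmod p$, $a^{-1}\bmod p$, the Legendre symbol, and irreducibility testing in $\mathbb F_p[X]$.

**Theorem 3.** $\mathrm{PRIMES}\in\mathsf{CLP}$.

Whether modular exponentiation, modular inversion and primality are in NC are long-standing questions; see [GHR95] for background. Fast parallel exponentiation is known for smooth moduli [vzG87] and in small characteristic [FT88], and with subexponentially many processors in general [AK88].

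Repeated squaring is in fact conjectured to be inherently sequential. This conjecture, due to Rivest, Shamir and Wagner [RSW96], underlies time-lock puzzles and verifiable delay functions [Pie19, Wes19]. We need only a weak, worst-case form. For a polynomial $T$, let $\mathrm{Sq}_T$ be the function
$$(N,x)\mapsto x^{2^{T(\lambda)}}\bmod N,\qquad N\text{ a $\lambda$-bit integer},\quad x\in\mathbb Z_N^*.$$

* **Assumption SS.** For every constant $c$ there is a polynomial $T$ such that $\mathrm{Sq}_T$ has no circuits of polynomial size and depth $O(\lambda^c)$.
* **Assumption SS$_\delta$** (for a constant $\delta>0$). The same holds for circuits of size $2^{O(\lambda^\delta)}$.

The usual cryptographic assumption is stronger. It says that depth $T^{\Omega(1)}$ is needed even for a random RSA modulus and a random $x$. For its subexponential version, see [LPS17].

**Theorem 4 (separations).**

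1. Under SS, for every constant $c$, some language in CLP has no circuits of polynomial size and depth $O(n^c)$. In particular $\mathsf{CL}\not\subseteq\mathsf{NC}/\mathrm{poly}$, so CL is contained in neither NC nor RNC.
2. Under SS$_\delta$, $\mathsf{CLP}\not\subseteq\mathsf{NSPACE}[n^\delta]$. In particular, CL is not contained in polylogarithmic space.

Theorems 1–3 are unconditional. An unconditional proof of $\mathsf{CLP}\not\subseteq\mathsf{NC}$ would separate P from NC. To our knowledge, Theorem 4 is the first separation of CL from NC under a standard hardness assumption.

### 1.3 The idea

A catalytic machine has no room to write down the successive squares of $u$. The usual alternative is to add each value to a dirty register and recompute it when needed. That costs a constant factor in time per squaring, and so stops at logarithmic depth.

We instead read the tape as a vector $y\in R^d$ together with the coefficients of homogeneous quadratic maps $Q_1,\dots,Q_k:R^d\to R^d$. Whatever these coefficients are, the composition $F=Q_k\circ\dots\circ Q_1$ satisfies
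$$F(uy)=u^{2^k}F(y).$$
Comparing two evaluations of $F$ therefore reveals $u^{2^k}$.

The main observation is that $F$ can be evaluated *in place*. Call $c$ a *witness* for $y$ if $\sum_j c_jy_j=1$. Given a witness, three reversible updates make a dirty register hold exactly $Q_i(y)$, with no additive mask. The old contents of the register are absorbed into the coefficients of $Q_i$. The next step reads this value directly, so the costs of the steps add instead of multiplying.

Finding a witness is an extended gcd problem, which is itself not known to be in NC. But $y$ is physically on the tape, so Euclid's algorithm can run in the space that $y$ occupies. If it finds no witness, we show how to compress $y$. This frees enough memory to solve the whole problem directly.

**Sources of techniques.** The last step follows the compress-or-random paradigm of [CLMP25]. Reversible register updates come from [BC92, BCKLS14], and the comparison of two runs is used in [BCKLS14, CP26]. Storing Euclid's shrinking remainders and growing cofactors together is the register sharing of Proos and Zalka [PZ03]. In-place linear algebra over small fields appears in [CGMPS25]. Dirty registers are also used for modular arithmetic in quantum circuits [Gid17, RV24], alongside $\Omega(\log N)$ clean bits.

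## 2. Preliminaries

A catalytic logspace machine has a read-only input of length $n$, a work tape of $O(\log n)$ clean bits, a write-only output, and a catalytic tape of $\mathrm{poly}(n)$ bits. For every input and every initial catalytic content, it must halt with the correct output and with the catalytic tape restored.

To compute a function in FCLP it suffices to compute any requested bit of it. FCLP is closed under composition, by the usual logspace argument: recompute bits of the inner function on demand, on a separate part of the catalytic tape.

We use two standard facts.

**Fact A** [CDL01, HAB02]. Iterated addition, iterated multiplication and division with remainder of integers are computable in logspace. So are multiplication of integer polynomials and division by a monic integer polynomial. Hence products of two elements of $\mathbb Z_N[X]/(f)$, and sums of polynomially many, are computable in logspace.

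**Fact B** [BCKLS14]. Functions in logspace-uniform $\mathsf{TC}^1$ are in FCLP. These include the characteristic polynomial of an integer matrix and its powers with unary exponent.

## 3. Programming the catalytic tape

Sections 3–6 prove Theorem 1. Fix an input of length $n$, which includes the index of the desired output bit. Ordinary square-and-multiply computes that bit in polynomial time with $S$ bits of memory, for a fixed polynomial $S=S(n)\ge n$.

### 3.1 Rescues

Suppose that at some moment the machine has $S$ catalytic cells that are all 0 or all 1, at addresses it can compute in logspace. It can then run the ordinary algorithm in those cells, copy the answer to a reserved clean bit, raise a flag, and reset the cells. We call this a **rescue**.

After a rescue, the computation continues as if nothing had happened. The flag is consulted only at the end. If it is raised, the machine outputs the reserved bit. It therefore suffices to build a machine that

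* always runs in polynomial time and restores the tape, and
* computes the correct answer on every run without a rescue.

### 3.2 Registers

Let $m$ be the bit length of $N$, and put $\ell=m+S$. A **register** is a block of $\ell$ catalytic bits, viewed as an integer $v\in[0,2^\ell)$. It is **valid** if $v<N\lfloor 2^\ell/N\rfloor$.

An invalid register has $v>2^\ell-2^m$, so its top $S$ bits are all 1. The machine first checks all its registers. If one is invalid, it performs a rescue and finishes. From now on, all registers are valid.

A register represents the residue $v \bmod N$. For $\alpha\in\mathbb Z_N$, the operation $v\mathrel{+}=\alpha$ replaces $v$ by
$$N\lfloor v/N\rfloor+\big((v+\alpha)\bmod N\big).$$
This preserves validity, and $v\mathrel{-}=\alpha$ undoes it bit for bit.

### 3.3 Readable values

Let $K$ be a set of registers. Let $g$ be a polynomial-length function of the input and of the integer contents of $K$. We say $g$ is **readable from $K$** if some procedure returns any requested bit of $g$, where the procedure

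* uses polynomial time and $O(\log n)$ clean bits,
* accesses no register outside $K$, and
* leaves the registers of $K$ as it found them.

The procedure may change $K$ temporarily, and it may perform rescues.

An **update** is an operation $v\mathrel{+}=\alpha$ in which $\alpha$ is readable from a set not containing $v$. A **program** is a polynomially long sequence of updates, described uniformly in terms of the step number.

**Lemma 5.**

1. A logspace function of the input and of constantly many values readable from $K$ is readable from $K$.
2. A program can be run, and exactly undone, in polynomial time with $O(\log n)$ clean bits.
3. Suppose a program accesses only $K$, and $g$ is readable from $K$. Then the value that $g$ would have after the program is readable from $K$.

*Proof.* (1) Simulate the logspace machine and read its arguments on demand.

(2) Consider an update with $\alpha\in[0,N)$. First compute and store the bit $\theta$ that says whether $(v\bmod N)+\alpha\ge N$. Then add the integer $\alpha-\theta N$ to $v$ in place, from the least significant bit, keeping a carry or borrow. Reading $\alpha$ does not access $v$, so its bits remain available throughout.

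The update does not change $\alpha$, so the negated update undoes it. To undo a program, run the negated updates in reverse order.

(3) Run the program, read the bit, and undo the program. ∎

Each use of Lemma 5 adds $O(\log n)$ clean bits and multiplies the time by a polynomial. We will nest it only to constant depth.

By convention, every logspace computation starts by reading all its arguments once. So if reading an argument causes a rescue, then reading the result does too.

## 4. Bézout coefficients for integers on the tape

**Lemma 6.** Let $v=(v_1,\dots,v_D)$ be a list of registers with $2S\le D\le\mathrm{poly}(n)$. There is an integer vector $\beta(v)$, readable from these registers, such that for every content of the registers one of the following holds:

* $\sum_j\beta_j(v)\,v_j=1$; or
* reading any bit of $\beta(v)$ causes a rescue.

*Proof.* If some register is zero, use its cells for a rescue and set $\beta(v)=0$. Assume from now on that all $v_j$ are positive.

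**Step 1: a reversible Euclidean algorithm.** Let two registers hold $A$ and $B$, and put $g=\gcd(A,B)$. Start from the state $(a,b,s,t)=(A,B,1,1)$. While $a\ne b$, apply
$$
(a,b,s,t)\mapsto
\begin{cases}
(a-b,\;b,\;s,\;t+s)&\text{if }a>b,\\
(a,\;b-a,\;s+t,\;t)&\text{if }a<b.
\end{cases}
\tag{1}
$$
All four entries stay positive. By induction, $\gcd(a,b)=g$ and
$$as+bt=A+B,\qquad tA\equiv a,\quad sB\equiv b\pmod{A+B}.\tag{2}$$
For example, in the first case $(t+s)A\equiv a-sB\equiv a-b$.

The process ends in a state $(g,g,s^*,t^*)$. By (2), $h=(t^*A-g)/(A+B)$ is an integer, and
$$g=(t^*-h)A-hB.\tag{3}$$

After a step of the first kind we have $t>s$, and after a step of the second kind $s>t$. Only the initial state has $s=t$. So the process can be reversed with no stored history. In fact, the reverse rule is rule (1) applied to the tuple $(t,s,b,a)$.

To obtain polynomial time, we group steps. If $a>b$, take the largest $j\ge0$ with $2^jb<a$, and perform $2^j$ steps at once:
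$$a\leftarrow a-2^jb,\qquad t\leftarrow t+2^js.$$
This at least halves $a$. The case $a<b$ and the reverse direction are symmetric. Thus $O(\ell)$ groups suffice in either direction.

**Step 2: running it in place.** Write $|x|$ for the bit length of $x$. By (2), both $as$ and $bt$ are less than $2^{\ell+1}$. Hence
$$|a|+|s|\le\ell+2,\qquad |b|+|t|\le \ell+2.\tag{4}$$

Extend each of the two registers by two clean cells at its high end. In the first, store $a$ at the low end and $s$ in reverse order at the high end, with zeros between them. Store $b$ and $t$ in the second register in the same way. Keep the four lengths in clean memory. These lengths and the four extra cells form the **header**, which has a fixed length $H=O(\log\ell)$.

A group of steps consists of comparisons, one shifted subtraction and one shifted addition. Each can be done in place with counters and a carry bit. By (4), the growing number never overlaps its neighbour.

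So we can run the process to its end and back with $O(\log n)$ clean bits. In particular, $g$ and $t^*$ are readable from the two registers.

**Step 3: coefficients or free space.** Consider the $S$ pairs $(v_1,v_2),\dots,(v_{2S-1},v_{2S})$, and determine the bit length of each pair's gcd in turn.

*Case I: every pair has $|g|\ge H+1$.* Run the process to its end on the first pair. Both registers now have $g$ at the low end, so their lowest $H+1$ bits agree. In the second register, overwrite these bits with the header followed by a 0. The clean memory that held the header is now available again. Do the same for each remaining pair.

This produces $S$ zero cells at fixed addresses, and we perform a rescue. Then, for each pair, load its header, copy the $H+1$ bits back from the first register, and run the process in reverse. Set $\beta(v)=0$.

If Case I does not hold, let $(A,B)$ be the first pair with $g<2^H$. Since $2^H=\mathrm{poly}(n)$, we can keep $g$ in clean memory and enumerate its prime divisors.

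*Case II: some prime $q\mid g$ divides every $v_j$.* Divide $v_1,\dots,v_S$ by $q$ in place, using long division with the remainder in clean memory. The top bit of each of these registers is now 0. Perform a rescue, and then multiply the registers by $q$ in place. Set $\beta(v)=0$.

*Case III: otherwise.* For each prime $q\mid g$, let $j(q)$ be the least index with $q\nmid v_{j(q)}$. Let $g_0$ be the product of the distinct primes dividing $g$, and put
$$\sigma=\sum_{q\mid g}\frac{g_0}{q}\,v_{j(q)}.$$
Modulo each prime divisor of $g$, exactly one term is nonzero. So $\gcd(\sigma,g)=1$. Find by search the $\kappa\in[0,g)$ with $\kappa\sigma\equiv1\pmod g$. (If $g=1$, then $\sigma=\kappa=0$.) By (3),
$$1=\kappa\sigma-\frac{\kappa\sigma-1}{g}\,\big((t^*-h)A-hB\big).$$
The right side is an integer combination of the $v_j$. Let $\beta(v)$ be its coefficient vector. It is a logspace function of $v$, $g$, $t^*$ and the index of the pair, so it is readable. ∎

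## 5. Witnesses over the ring $R$

Let $r=\deg f$ and $d=r+2S$. An element of $R$ is represented by $r$ registers holding its coefficients. We also reserve an auxiliary row $z$ of $d$ registers.

**Lemma 7.** Let $y\in R^d$ be held in $rd$ registers disjoint from $z$. There is a vector $c(y)\in\mathbb Z_N^d$, depending only on the input and the contents of those registers, and readable from them together with $z$, such that one of the following holds:

* $\sum_j c_j(y)\,y_j=1$ in $R$; or
* reading any bit of $c(y)$ causes a rescue.

*Proof.* Arrange the registers in $r+1$ rows of length $d$. For $i\le r$, row $i$ holds the coefficients of $X^{r-i}$ in $y_1,\dots,y_d$. Row $r+1$ is $z$. We want a linear functional that is 1 on row $r$ and 0 on rows $1,\dots,r-1$.

Consider the following program, with stages $i=1,\dots,r$. In stage $i$, let $\rho$ be the current content of row $i$. Apply Lemma 6 to the $d-i\ge2S$ registers $\rho_{i+1},\dots,\rho_d$, and call the resulting coefficients $\beta_{i+1},\dots,\beta_d$. For every row $x$ below row $i$, perform
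$$x_i\mathrel{+}=(1-\rho_i)\sum_{j>i}\beta_jx_j,\qquad\text{and then}\qquad x_j\mathrel{-}=\rho_jx_i\quad\text{for all }j>i.$$
No target is needed to read its own increment, so these are updates. Row $i$ itself is left unchanged.

Stage $i$ applies the same linear map $\Gamma_i:\mathbb Z_N^d\to\mathbb Z_N^d$ to each lower row. These maps do not depend on $z$. Put $\Gamma=\Gamma_r\circ\dots\circ\Gamma_1$, and define $c(y)$ by
$$(\Gamma x)_r=\sum_jc_j(y)\,x_j\qquad\text{for all }x\in\mathbb Z_N^d.$$

*Readability.* Let $\mathbf 1_j$ be the $j$th unit vector. By linearity,
$$c_j(y)=(\Gamma(z+\mathbf 1_j))_r-(\Gamma z)_r.$$
The second term is the residue in $z_r$ after the program. The first is the residue there when the program is preceded by $z_j\mathrel{+}=1$. Both are readable by Lemma 5, uniformly in $j$.

*Correctness.* Suppose that no rescue occurs. Then $\sum_{j>i}\beta_j\rho_j=1$ in stage $i$, so
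$$\Gamma_i\rho=(\rho_1,\dots,\rho_{i-1},1,0,\dots,0).$$
Here $\rho$ is the image of the original row $i$ under $\Gamma_{i-1}\circ\dots\circ\Gamma_1$. Every later map fixes all vectors supported on the first $i$ coordinates. Hence $\Gamma$ sends the original row $i$ to the displayed vector. The $r$th coordinate of that vector is 0 for $i<r$ and 1 for $i=r$, as required. ∎

## 6. Proof of Theorem 1

The following identity lets us write an exact value into a dirty register.

**Lemma 8 (exchange).** Let $w,\gamma$ be column vectors over $R$ with $\gamma^{\mathsf T}w=1$. Let a vector $y$ and a matrix $Z$ of matching dimensions have arbitrary initial values $y_0$ and $Z_0$. After
$$y\mathrel{+}=Zw;\qquad Z\mathrel{-}=y\gamma^{\mathsf T};\qquad y\mathrel{+}=Zw,$$
we have $y=Z_0w$.

*Proof.* Let $y_1=y_0+Z_0w$. The final value of $y$ is
$$y_1+(Z_0-y_1\gamma^{\mathsf T})w=y_1+Z_0w-y_1=Z_0w.\qquad∎$$

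**The program.** Let $e_1\dots e_k$ be the binary expansion of $e$, most significant bit first. Besides $z$, allocate registers for vectors $y^{(0)},\dots,y^{(k)}\in R^d$ and matrices $Z^{(1)},\dots,Z^{(k)}\in R^{d\times d^2}$. This takes $O(krd^3\ell)=\mathrm{poly}(n)$ catalytic bits.

For $(\mu,\mu')\in\{(1,1),(u,u')\}$, define a program $\Pi_\mu$ with stages $i=1,\dots,k$. In stage $i$, write
$$w=\mu^{e_i}\;y^{(i-1)}\otimes y^{(i-1)},\qquad \gamma=(\mu')^{e_i}\;c(y^{(i-1)})\otimes c(y^{(i-1)}).$$
These two vectors are not stored. They are readable from $y^{(i-1)}$ and $z$, by Lemma 7 and Fact A. The stage performs
$$y^{(i)}\mathrel{+}=Z^{(i)}w;\qquad Z^{(i)}\mathrel{-}=y^{(i)}\gamma^{\mathsf T};\qquad y^{(i)}\mathrel{+}=Z^{(i)}w.$$

In each of the three operations, the block being changed is disjoint from the registers needed to read the increment. Each operation is thus a sequence of updates, and $\Pi_\mu$ is a program. In particular it can be undone on every tape, whether or not the vectors $c(\cdot)$ are witnesses.

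**The output.** Define two values, both by starting from the initial tape:

* $\hat y$ is the value of $y^{(k)}$ after $\Pi_u$;
* $c^*$ is the value of $c(y^{(k)})$ after $\Pi_1$.

Both are readable by Lemma 5(3). Hence $\sum_jc^*_j\hat y_j\in R$ is readable. The machine outputs the requested bit of this sum, unless a rescue has occurred.

**Correctness.** Suppose that no rescue occurs. By Lemma 7, in every stage of either program,
$$\gamma^{\mathsf T}w=(\mu\mu')^{e_i}\Big(\sum_jc_j(y^{(i-1)})\,y^{(i-1)}_j\Big)^2=1.$$

Let $Z_0^{(i)}$ be the initial value of $Z^{(i)}$. This is also its value at the start of stage $i$. Let $y_\mu^{(i)}\in R^d$ be the value of $y^{(i)}$ after $\Pi_\mu$. This is also its value at the end of stage $i$. Then $y^{(0)}_u=y^{(0)}_1$, and Lemma 8 gives
$$y^{(i)}_\mu=\mu^{e_i}\,Z_0^{(i)}\big(y_\mu^{(i-1)}\otimes y_\mu^{(i-1)}\big).$$

Put $E_0=0$ and $E_i=2E_{i-1}+e_i$, so that $E_k=e$. Since $R$ is commutative, induction on $i$ gives
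$$y_u^{(i)}=u^{E_i}\,y_1^{(i)}.$$
By Lemma 7 again, $c^*$ is a witness for $y_1^{(k)}$. Therefore
$$\sum_jc_j^*\hat y_j=u^e\sum_jc^*_j\,\big(y_1^{(k)}\big)_j=u^e.$$

**Resources.** The output routine calls the programs $\Pi_\mu$ and the reader of Lemma 7. The programs $\Pi_\mu$ call the reader of Lemma 7, which calls the reader of Lemma 6, which runs the in-place Euclidean algorithm. No stage of a program calls an earlier stage, because the values it needs are already on the tape.

The nesting depth is therefore an absolute constant. The machine uses $O(\log n)$ clean bits and polynomial time, and it restores every initial tape. ∎

## 7. Prime moduli and primality

### 7.1 Inversion

Fermat's formula $a^{-1}=a^{p-2}$ cannot be used directly, since Theorem 1 would need $a^{-1}$ as input. Instead we raise a different element, whose inverse is known, to a large power.

**Lemma 9.** There is an FCLP function $\mathrm{Inv}(a,N)$, defined for all $N\ge2$ and $a\in\mathbb Z_N$, that equals $a^{-1}$ whenever $N$ is prime and $a\ne0$.

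*Proof.* If $N$ is even, output 1. If $N$ is odd and $a\equiv4$, output $((N+1)/2)^2\bmod N$. Otherwise put
$$q(X)=X^2+(a-2)X+1,\qquad f(X)=(X-1)^2q(X),\qquad E=N^2-1.$$
Since $f(0)=1$, the polynomial $(1-f(X))/X$ is an inverse of $X$ in $\mathbb Z_N[X]/(f)$. Compute $X^E\bmod f$ by Theorem 1, and output the negative of its $X^3$ coefficient.

Suppose $N=p$ is an odd prime and $a\not\equiv0,4$. The discriminant of $q$ is $a(a-4)\neq0$. Also $q(0)=1$ and $q(1)=a\ne0$. So $(X-1)q(X)$ has three distinct roots in $\mathbb F_{p^2}^*$, and
$$X^E-1=(X-1)\,q(X)\,h(X)$$
for some $h\in\mathbb F_p[X]$.

Divide by $X-1$ and evaluate at 1. This gives $E=a\,h(1)$, so $h(1)=-a^{-1}$. Reducing $h$ modulo $X-1$ shows that
$$X^E\bmod f=1+h(1)\,(X-1)\,q(X).$$
The $X^3$ coefficient of this polynomial is $-a^{-1}$. ∎

### 7.2 Proof of Theorem 2

Let $M$ be $k\times k$. If $e\le k$, use Fact B. Otherwise, use Fact B to compute the characteristic polynomial of $M$ modulo $N$. Write it as $\chi(X)=X^jg(X)$, with $g$ monic and $g(0)\neq0$. If $g=1$, then $M^e=0$ by the Cayley–Hamilton theorem.

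If $g\ne1$, set $b=g(0)$ when $g(0)=\pm1$, and $b=\mathrm{Inv}(g(0),N)$ otherwise. If $b\,g(0)\ne1$, output $\bot$. This cannot happen when $N$ is prime or $\det M=\pm1$.

Otherwise $-b\,(g(X)-g(0))/X$ is an inverse of $X$ modulo $g$. Theorem 1 gives $q(X)=X^{e-j}\bmod g$. Then $X^e\equiv X^jq(X)\pmod\chi$, so $M^e=M^jq(M)$. This is computable by Facts A and B.

Scalar powers are the case $k=1$. For odd $p$, the Legendre symbol is $a^{(p-1)/2}\bmod p$. Finally, let $F\in\mathbb F_p[X]$ have positive degree. Make it monic using Lemma 9, and let $C$ be its companion matrix. Then $F$ is irreducible exactly when it is coprime to $X^{p^i}-X$ for all $1\le i\le(\deg F)/2$. Equivalently, $\det(C^{p^i}-C)\ne0$ for all such $i$. ∎

### 7.3 Proof of Theorem 3

We use the theorem of Agrawal, Kayal and Saxena [AKS04], in the form given in [Gra05].

> Let $N\ge2$, and let $r<N$ be coprime to $N$, with $N$ of multiplicative order greater than $(\log_2N)^2$ modulo $r$. Then $N$ is prime if and only if it is not a perfect power, it has no prime factor at most $r$, and
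> $$(X+a)^N=X^N+a\quad\text{in }\mathbb Z_N[X]/(X^r-1)$$
> for all $1\le a\le\sqrt r\log_2N$.

A prime satisfies this identity for every $a$, and $\sqrt r\log_2N\le r$. So we may test all $1\le a\le r$.

**Choosing $r$.** Let $N$ have $m$ bits. The integer $6N\prod_{i\le m^2}(N^i-1)$ has $O(m^5)$ prime factors, so some prime $r=O(m^6)$ does not divide it. Find the least such $r$ in logspace. Then $r\ge5$, and $N$ has order greater than $m^2$ modulo $r$.

If $N\le r$, decide by trial division. Otherwise reject if $N$ has a prime factor at most $r$. In the remaining case, $N$ is coprime to 6.

**Perfect powers.** If $x\equiv1\pmod q$, then $x^{-1}\equiv\sum_{i<m}(1-x)^i\pmod{q^m}$. For $q\in\{2,3\}$, this supplies in logspace all the inverses needed below.

* If $N=b^k$ with $k$ odd and $3\le k\le m$, then $b=N^\kappa\bmod2^m$, where $\kappa k\equiv1\pmod{2^m}$. This holds because $\mathbb Z_{2^m}^*$ has order $2^{m-1}$.
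* If $N=b^2$, then $N\equiv1\pmod3$ and $N^{(3^m+1)/2}\equiv\pm b\pmod{3^m}$. This holds because one of $\pm b$ lies in the group of residues congruent to 1 modulo 3, which has order $3^{m-1}$.

Compute these $O(m)$ candidate roots by Theorem 1, check each by Fact A, and reject if one is a root.

**The identities.** Multiplication by $X+a$ on $\mathbb Z_N[X]/(X^r-1)$ is an $r\times r$ matrix. Raise it to the power $N$ by Theorem 2. If the result is $\bot$, then $N$ is composite. Otherwise read off $(X+a)^N$ and compare it with $X^{N\bmod r}+a$. Accept if all comparisons succeed. ∎

### 7.4 Inversion for composite moduli, with advice

**Corollary 10.** With polynomial-length read-only advice that depends only on the input length, a CLP machine can decide whether $\gcd(a,N)=1$. When this holds, it can compute $a^{-1}\bmod N$ and $a^e\bmod N$.

*Proof.* Let $N$ have $m$ bits. We may assume that $m$ exceeds a fixed constant. Let $a$ be a unit, and choose $s$ uniformly from $[0,2^m)$. Then $P=as\bmod N$ takes each value with probability at least $1/(2N)$. By Chebyshev's estimate, $P$ is a prime not dividing $N$ with probability $\Omega(1/m)$.

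There are at most $2^{2m}$ pairs $(a,N)$. By a union bound, some list of $O(m^2)$ values of $s$ contains a successful value for every coprime pair. The advice consists of one such list for each $m\le n$.

For a successful $s$, put $j=-\mathrm{Inv}(N\bmod P,P)\bmod P$. Then $(1+jN)/P$ is an inverse of $P$ modulo $N$, so $s(1+jN)/P$ is an inverse of $a$.

Try every $s$ on the list and verify each well-defined candidate by multiplication. Some candidate passes exactly when $a$ is a unit. Theorem 1 then gives $a^e$. ∎

## 8. Proof of Theorem 4

For a polynomial $T$, let $L_T$ be the set of tuples $(N,x,x',j)$ such that

* $x,x'\in\mathbb Z_N$ and $xx'\equiv1\pmod N$, and
* bit $j$ of $x^{2^{T(\lambda)}}\bmod N$ is 1, where $\lambda$ is the bit length of $N$.

Encode these tuples with $n=4\lambda$ bits. The exponent $2^{T(\lambda)}$ can be written out in logspace. So Theorem 1, with $f=X$, gives $L_T\in\mathsf{CLP}$ for every polynomial $T$.

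The extended Euclidean algorithm computes $x'$ from $(N,x)$ by circuits of size $O(\lambda^{c_0})$, for an absolute constant $c_0$ that does not depend on $T$. Suppose $L_T$ has circuits of size $s(n)$ and depth $D(n)$. Compute $x'$, and then compute all $\lambda$ output bits in parallel. This gives circuits for $\mathrm{Sq}_T$ with
$$\text{size }\ O(\lambda^{c_0})+\lambda\,s(4\lambda)\qquad\text{and depth }\ O(\lambda^{c_0})+D(4\lambda).$$

(1) Given $c$, let $T$ be the polynomial that SS provides for the constant $\max(c,c_0)$. Then $L_T$ has no circuits of polynomial size and depth $O(n^c)$.

(2) Every language in $\mathsf{NSPACE}[n^\delta]$ has circuits of size $2^{O(n^\delta)}$ and depth $O(n^{2\delta})$, obtained by repeatedly squaring the adjacency matrix of the configuration graph [Bor77]. Let $T$ be the polynomial that SS$_\delta$ provides for the constant $\max(2\delta,c_0)$. Then $L_T\notin\mathsf{NSPACE}[n^\delta]$. ∎

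The reduction is uniform. To conclude only that $\mathsf{CL}\not\subseteq\mathsf{NC}$, it suffices to assume SS against uniform circuits.

## 9. What remains open

For a composite modulus, Theorem 1 needs the inverse of the base. Corollary 10 removes this need only for units, and only with advice. We do not show that integer gcd is in CL: Lemma 6 applies to integers on the catalytic tape, not to integers on the read-only input.

The method relies on the homogeneity of powering and does not evaluate general circuits. We do not resolve whether $\mathsf{NC}^2\subseteq\mathsf{CL}$, $\mathsf P\subseteq\mathsf{CL}$ or $\mathsf{CL}\subseteq\mathsf P$.
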